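\documentclass[11pt]{amsart}
\usepackage[left=3cm, right=3cm, top=2.8cm, bottom=2.8cm]{geometry}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Fb}{\overline{\mathbb F}_p}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\fd}{{\mathfrak d}}
\newcommand{\ov}{\overline}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\Tr}{{\rm Tr}}

\begin{document}
\title[Skeleton sheaves over infinite fields]{The existence theorem for skeleton sheaves over infinite finitely generated fields}
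\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}\emph{Abstract.}
Let $X$ be a smooth variety over an infinite finitely generated field. We prove that a compatible family of $\ell$-adic sheaves on the curves of $X$ comes from a lisse sheaf on $X$ if and only if its ramification is bounded. This is the analogue, in every rank and every characteristic, of a conjecture of Deligne over finite fields. We also show that Wiesend's covering data on $X$ are effective when their index and their ramification are bounded.
\end{quote}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:Intro}
Let $X$ be a smooth connected quasi-projective scheme over a field $k$. By a curve on $X$ we mean the normalization $C \to X$ of a closed integral subscheme of dimension one. Let $E$ be a finite extension of $\Q_\ell$, where $\ell \neq {\rm char}(k)$. A \emph{skeleton $E$-sheaf} of rank $r$ on $X$ consists of lisse $E$-sheaves $V_C$ and $V_x$ of rank $r$, one for each curve $C$ and one for each closed point $x$. These are required to have isomorphic semisimplifications at every point of $C$ above $x$.

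Suppose that $k$ is finite. Deligne conjectured that a skeleton sheaf with bounded ramification comes from a lisse sheaf on $X$ (see \cite{EK}). Drinfeld \cite{Drinfeld} proved this for skeleton sheaves which become tame on a dominant \'etale $X$-scheme, using the method of Wiesend \cite{Wiesend}, \cite{KSc}. In rank one, the conjecture is the existence theorem of class field theory with modulus. It is due to Kerz and Saito \cite{KeS} in odd characteristic, and to Binda, Krishna and Saito \cite{BKS} in general.

Neither method applies to wildly ramified sheaves of higher rank. The proofs in \cite{KeS} and \cite{BKS} pass through Chow groups of 0-cycles, which see only abelian covers. Wiesend's method requires the fibers of a pencil to have finitely many geometric covers of a given degree. Wild covers have moduli, so one has to show that a point of a moduli space, chosen separately for each fiber, depends algebraically on the fiber.

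In this paper, we solve this problem when $k$ is an infinite finitely generated field, for instance a global function field. We obtain the existence theorem over such fields in all ranks and all dimensions. The statement cannot simply be spread out to a finite field. The sheaf $V_C$ extends at best over an open part of a model which depends on $C$, so the data attach no Frobenius class to a closed point of a model of $X$.

\subsection{The main results}\label{sec:Results}
Fix an embedding $X \subset \P^N_k$. For a curve $C$ on $X$, let $\ov{C}$ be its regular completion, and let $\deg C$ be the degree of $\sO(1)$ on $\ov{C}$. A family of finite \'etale covers $Y_C \to C$ of bounded degree has \emph{bounded ramification} if there is a constant $c$ such that the discriminant divisors on $\ov{C}$ satisfy
\begin{equation}\label{eqn:bounded}
\deg \fd(Y_C/C) \le c \deg C \quad \mbox{for all } C.
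\end{equation}
A skeleton sheaf has bounded ramification if this holds for the Galois covers cut out by the semisimplified residual representations of the $V_C$. The condition is automatic in characteristic zero.

\begin{thm}\label{thm:Main-1}
Let $X$ be a smooth connected quasi-projective scheme over an infinite finitely generated field, and let $(V_C, V_x)$ be a skeleton $E$-sheaf on $X$. The following are equivalent.
\begin{enumerate}
\item The skeleton sheaf has bounded ramification.
\item There is a semisimple lisse $E$-sheaf $V$ on $X$ such that $V|_C$ and $V_C$, as well as $V|_x$ and $V_x$, have isomorphic semisimplifications for all $C$ and $x$.
\end{enumerate}
The sheaf $V$ is unique up to isomorphism.
\end{thm}

A \emph{covering datum} on $X$ consists of open normal subgroups $N_C \subset \pi_1(C)$ and $N_x \subset \pi_1(x)$ which have the same inverse image at every point of $C$ above $x$. It is \emph{effective} if these subgroups are the inverse images of one open normal subgroup of $\pi_1(X)$. For schemes of finite type over $\Z$, effectivity is proved in \cite{Wiesend} and \cite{KSc}, under a tameness assumption in positive characteristic. The next result allows arbitrary finite groups and wild ramification.

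\begin{thm}\label{thm:Main-2}
Let $X$ be as in Theorem~\ref{thm:Main-1}. A covering datum on $X$ is effective if and only if the covers defined by the $N_C$ have bounded degree and bounded ramification.
\end{thm}

\begin{cor}\label{cor:Main-3}
Let $X$ be as above and let $G$ be a finite group. Suppose given $G$-torsors $Y_C$ and $Y_x$ on the curves and closed points of $X$, which are isomorphic at every point of $C$ above $x$. If the $Y_C$ have bounded ramification, then these torsors are the restrictions of a $G$-torsor on $X$, unique up to isomorphism.
\end{cor}

These results fall short of Deligne's conjecture itself. Our argument uses a nonzero derivation of the ground field, and gives nothing when that field is finite. We also keep the coefficient field $E$ fixed, as in \cite[Theorem~2.5]{Drinfeld}. Finally, the discriminants in \eqref{eqn:bounded} are computed over $k$. For imperfect $k$, this asks for more than a bound on the Swan conductors over $\ov{k}$.

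\subsection{Outline of proofs}\label{sec:Outline}
Following Wiesend, Kerz--Schmidt and Drinfeld, we first trivialize the data on a cover of a dense open subset of $X$ and then descend. In characteristic zero their arguments need only small changes. What is new is the trivialization in characteristic $p$.

We reduce to $k = \kappa(t)$ and study a cover of the affine line over $k$ of bounded degree and discriminant. We show that its wild ramification along every place of $\kappa(t)$ is controlled by its fibers over one fixed finite set of points $a + a't$. That wild ramification can be read off from transversal curves is a familiar principle (see \cite{Saito}), and criteria for good reduction which use all integral points are studied in \cite{Gatine}. We need a finite set of points which is independent of the cover and of the place.

We then deduce that the cover has an equation of bounded height. The tool is the contracting property of the Cartier operators, known from Christol's theorem \cite{Christol}. For the covers given on the fibers of a pencil, the finitely many test points sweep out hypersurfaces, on which the theorem holds by induction. So these covers have uniformly bounded height when the fiber is defined by constants. An ultraproduct argument, in the spirit of the treatment of Hilbert's irreducibility theorem in \cite{GR}, shows that they vary algebraically.

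The descent step is in \S~\ref{sec:Data}. The local and global estimates are in \S~\ref{sec:Local} and \S~\ref{sec:Height}. We trivialize the data in \S~\ref{sec:Triv} and deduce the main results in \S~\ref{sec:Main}.

\section{Class functions on points and curves}\label{sec:Data}
In this section, we collect some standard facts and prove the descent statement.

\subsection{Notations}\label{sec:Notn}
From now on, $k$ is an infinite finitely generated field, and $X \subset \P^N_k$ is smooth, connected and locally closed of dimension $m$. A cover is a finite \'etale surjective morphism. A class function on a normal scheme is a locally constant, conjugation invariant function on the fundamental group of each component, with values in a finite set. Class functions can be pulled back, and we suppress base points.

We use three remarks on \eqref{eqn:bounded}. First, $\deg(\ov{C} \setminus C) = O(\deg C)$, because the boundary of $X$ is cut out by forms of bounded degree. So the condition is preserved on passing to subcovers, and to further tame covers of bounded degree.

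Second, the condition passes to locally closed subschemes of $X$.

Third, it holds for the restrictions of a cover $Y \to X$ of degree $n$ (compare \cite[\S~3.3]{EK}). Indeed, let $\ov{Y}$ be the normalization of the closure of $X$ in $Y$. For large $d$, finitely many open sets cover $X$, on each of which $n$ global sections of $\sO_{\ov{Y}}(d)$ form a basis. The discriminant of such a basis is a section of $\sO(2nd)$, and its pull-back to $\ov{C}$ is divisible by $\fd(Y_C/C)$.

\subsection{Points and curves}\label{sec:PC}

\begin{lem}\label{lem:Hilbert}
Let $Z$ be a connected normal $k$-scheme of finite type, and let $\Gamma$ be a finite quotient of $\pi_1(Z)$. Then $\pi_1(z) \to \Gamma$ is surjective for some closed point $z$. In particular, a class function on $Z$ is determined by its restrictions to closed points.
\end{lem}
\begin{proof}
We may replace $Z$ by a dense open subset of $(Z_{k'})_{\rm red}$, with $k'/k$ finite and purely inseparable. So we may assume that $Z$ is a cover of an open subset of an affine space. Since $k'$ is Hilbertian \cite[Chapter~13]{FJ}, the $\Gamma$-cover has a connected fiber over a rational point of this subset.
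\end{proof}

\begin{lem}\label{lem:Cheb}
Let $k$ have characteristic $p > 0$, and let $Z$ be \'etale and of finite type over $\A^j_k$. Then a class function on $Z$ is determined by its restrictions to the closed points whose $j$ coordinates lie in $\Fb$.
\end{lem}
\begin{proof}
Spread out $Z$ and a Galois cover of it over $\A^j \times T$, where $T$ is smooth over $\F_p$ with function field $k$. Every element of the Galois group is a Frobenius at a closed point $y$ of the model of $Z$, by \cite[Theorem~7]{Serre}. The fiber of this model over the image of $y$ in $\A^j_{\F_p}$ is \'etale over $T$, hence normal. The generic point $z$ of its component through $y$ has coordinates in $\Fb$, and the image of $\pi_1(z)$ contains the Frobenius at $y$.
\end{proof}

\begin{lem}\label{lem:Curves}
Let $Z$ be regular, connected, quasi-projective and generically smooth over $k$. Suppose given a germ of a regular curve at each of finitely many closed points. Then there is a closed integral curve in $Z$ which is regular at these points and agrees with the germs to any prescribed order.
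\end{lem}
\begin{proof}
We regard $Z$ as a geometrically irreducible scheme over its field of constants. Intersect $\dim Z - 1$ general hypersurfaces of large degree which contain the truncated germs. Regularity at the given points is a nonempty open condition. Away from these points the intersection is irreducible by \cite[Th\'eor\`eme~6.3]{Jou}. As the ground field is infinite, both conditions can be met.
\end{proof}

\subsection{Descent}\label{sec:Descent}
A \emph{class datum} $\chi$ on $X$ consists of class functions $\chi_C$ and $\chi_x$, with values in one finite set, which agree at every point of $C$ above $x$. Let $Z$ be a normal $X$-scheme of finite type. We say that $\chi$ is \emph{lisse on $Z$} if some class function on $Z$ induces the pull-backs of the $\chi_x$ at all closed points of $Z$. This function is unique by Lemma~\ref{lem:Hilbert}. The following is a variant of the effectivity argument of \cite[\S~4]{KSc}.

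\begin{prop}\label{prop:Descent}
Let $U \subset X$ be dense and open, and let $\Gamma$ be a finite quotient of $\pi_1(U)$. Suppose that for every curve $C$ meeting $U$, the restriction of $\chi_C$ to $C_U$ factors through $\pi_1(C_U) \to \Gamma$. Then $\chi$ is lisse on $X$.
\end{prop}
\begin{proof}
Choose $x_0 \in U$ such that $\pi_1(x_0)$ maps onto $\Gamma$. Call a curve good if its image passes through $x_0$ and is regular there. For a good curve $C$, the function $\chi_C$ defines a class function $\chi_\Gamma$ on $\Gamma$. It is determined by $\chi_{x_0}$, so it does not depend on $C$. Consider the normal subgroup
\[
N = \{h \in \Gamma \mid \chi_\Gamma(gh) = \chi_\Gamma(g) \mbox{ for all } g \in \Gamma\},
\]
and let $Y \to U$ be the cover with group $\Gamma/N$. Since $\chi_C$ is a function on $\pi_1(C)$, the inertia groups at the points of $C \setminus C_U$ map into $N$. Thus $Y$ is unramified on every good curve.

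We claim that $Y$ extends to a cover of $X$. If it does not, then by \cite[Proposition~2.3]{KSc} there is a curve $C_0$ meeting $U$ such that $Y$ is ramified at a point $y \in C_0$. After blowing up closed points outside $U$, we may assume that $C_0$ is embedded near $y$. Write the completed local ring of the blow-up at $y$ as $k(y)[[s, s_2, \ldots, s_m]]$, with $C_0$ given by $s_2 = \cdots = s_m = 0$. Choose a function on $Y$, integral over the local ring at $y$, whose characteristic polynomial has nonzero discriminant on $C_0$.

Lemma~\ref{lem:Curves} gives a good curve $C$ which is defined at $y$ by equations $s_i = \varphi_i(s)$, where the $\varphi_i$ vanish to arbitrarily high order. By Krasner's lemma, $Y$ induces isomorphic \'etale $k(y)((s))$-algebras on $C$ and $C_0$. So $Y$ is ramified on $C$, a contradiction.

Hence $\chi_\Gamma$ is a class function on $X$ which induces $\chi_C$ on every good curve. By Lemma~\ref{lem:Curves}, every closed point $x$ is a regular point of the image of a good curve. So $\chi_\Gamma$ induces $\chi_x$.
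\end{proof}

\section{Covers of the affine line}\label{sec:Local}
In this section, all fields have characteristic $p > 0$. We show that finitely many fibers control the reduction of a cover of the affine line.

\subsection{The discriminant}\label{sec:Disc}
Let $L$ be a field and let $A$ be a finite \'etale $L[x]$-algebra of rank $n$. We write $A_\sigma = A/(x - \sigma)$ for $\sigma \in L$. Let $A_\infty$ be the integral closure of $\sO_{\P^1, \infty}$ in $A \otimes_{L[x]} L(x)$. Then $A$ and $A_\infty$ define a vector bundle $\sE$ on $\P^1_L$. We put
\[
\delta(A) = -\deg \sE, \qquad A_{\le d} = H^0(\P^1_L, \sE(d)) = A \cap x^d A_\infty .
\]
The discriminant of $A_\infty$ has valuation $2\delta(A)$. For $u \in A_{\le d}$, the $i$-th coefficient of the characteristic polynomial of $u$ has degree at most $id$ in $x$.

Suppose that $\delta(A) \le \delta$. Since $H^0(\sE(-1)) = 0$, we have
\begin{equation}\label{eqn:split}
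\sE \cong \sO(-a_1) \oplus \cdots \oplus \sO(-a_n), \qquad 0 \le a_i \le \delta.
\end{equation}
So $A$ has a basis in $A_{\le \delta}$. For a field extension $L'/L$, we have $\delta(A \otimes L') \le \delta$ and $(A \otimes L')_{\le d} \subset A_{\le d + \delta} \otimes L'$.

Let $q$ be a power of $p$ and let $e_1, \ldots, e_n$ be a basis of $A_\infty$. The discriminant of the $e_i^q$ is the $q$-th power of that of the $e_i$. Hence the $e_i^q$ span a submodule of $A_\infty$ of colength at most $\delta(q-1)$. It follows that every $u \in A_{\le \delta}$ can be written as
\begin{equation}\label{eqn:Frob}
u = \sum_i r_i e_i^q, \qquad r_i \in L(x), \quad \deg r_i \le \delta q,
\end{equation}
where the degree of a rational function is its pole order at infinity.

If $L_0 \subset L$ are algebraically closed, then base change from covers of $\A^1_{L_0}$ to covers of $\A^1_L$ is fully faithful. We say that the covers in its essential image are defined over $L_0$.

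\begin{lem}\label{lem:Field}
Let $L$ be algebraically closed. A cover of $\A^1_L$ which is defined over two algebraically closed subfields is defined over their intersection $L_0$.
\end{lem}
\begin{proof}
Evaluate the elements of $A_{\le \delta}$ on the fibers over $n\delta + 1$ points of $\Fb$. The image is a subspace of $L^{n(n\delta+1)}$ which is rational over both subfields. Its reduced echelon basis therefore has entries in $L_0$. As $A_{\le \delta}$ generates $A$, we can choose $u \in A_{\le \delta}$ which takes its values on these fibers in $L_0$ and separates the points of one of them. By interpolation, the characteristic polynomial $P$ of $u$ lies in $L_0[x,z]$. The cover is the normalization of the curve $P = 0$.
\end{proof}

\subsection{A finite test for wild reduction}\label{sec:Test}
Fix $n$, $\delta$ and a power $q \ge pn$ of $p$. We put
\begin{equation}\label{eqn:M}
M = n(\delta q + 1).
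\end{equation}
Let $\kappa$ be algebraically closed, and let $R = \kappa[[\pi]]$ and $K = \kappa((\pi))$. Let $A$ be a finite \'etale $K[x]$-algebra of rank $n$ with $\delta(A) \le \delta$. For $u \in A \otimes \ov{K}$ we put $|u| = \max_i \|c_i\|^{1/i}$, where $c_i$ is the $i$-th coefficient of the characteristic polynomial of $u$ and $\|\cdot\|$ is the Gauss norm. This is the spectral norm. We have $|u| \le 1$ if and only if $u$ is integral over $\ov{R}[x]$, where $\ov{R}$ is the valuation ring of $\ov{K}$.

\begin{thm}\label{thm:Local}
Let $\Sigma \subset \kappa^2$ be a set which lies on no plane curve of degree at most $M$. Consider the \'etale $K$-algebras $A_{a + a'\pi}$ for $(a,a') \in \Sigma$.
\begin{enumerate}
\item If their discriminants have valuation at most $c$, then $|\partial_x u| \le |\pi|^{-3c}|u|$ for all $u \in A \otimes \ov{K}$.
\item If they are tame, and $\Sigma$ contains more than $M$ points with $a' = 0$, then $|\partial_x u| \le |u|$ for all $u \in A \otimes \ov{K}$.
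\end{enumerate}
\end{thm}

Let $\sA$ be the integral closure of $R[x]$ in $A$. We normalize the valuations $v$ at the minimal primes over $\pi\sA$ by $v(\pi) = 1$.

\begin{lem}\label{lem:Gen}
The $R[x]$-module $\sA$ is generated by $\sA \cap A_{\le \delta}$.
\end{lem}
\begin{proof}
The normalization $\mathcal{Y}$ of $\P^1_R$ in $A$ is a normal surface, so it is finite and flat over $\P^1_R$. It defines a vector bundle $\sE$ whose special fiber $\sE_0$ has degree $-\delta(A)$. It is enough to show that $H^0(\sE_0(-1)) = 0$. Indeed, $\sE_0$ then splits as in \eqref{eqn:split}. So $\sE_0(\delta)$ is globally generated and has no $H^1$, and hence $\sE(\delta)$ is globally generated.

Lift a nonzero section of $\sE_0(-1)$ to functions $u$ and $u'$ on the two standard charts of $\mathcal{Y}$. Here $xu'$ is regular on the chart at infinity, and $u \equiv u'$ modulo $\pi$ on the overlap. We have $\min_v v(u) = j/e < 1$ for some integers $j \ge 0$ and $e \ge 1$. The functions $u^e/\pi^j$ and $(xu')^e/\pi^j$ are regular on their charts by normality. Moreover, $v(u^e - u'^e) > j$ for all $v$.

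Thus $u^e/\pi^j$ defines a nonzero regular function on the reduced special fiber of $\mathcal{Y}$ which vanishes over $x = \infty$. This is impossible, because every component of that fiber is proper and maps onto $\P^1_\kappa$.
\end{proof}

As $K/K^q$ is purely inseparable, we have $A = A_0 \otimes_{K^q} K$ for a unique finite \'etale $K^q[x]$-subalgebra $A_0$, which contains $A^q$. This gives a $\Z/q$-grading
\[
A = \bigoplus_{0 \le j < q} \pi^j A_0 .
\]
Let $\partial_\pi$ be the derivation of $A$ which extends $d/d\pi$ and kills $x$. It acts on $\pi^j A_0$ by $j/\pi$.

\begin{lem}\label{lem:Stable}
In case (1) of Theorem~\ref{thm:Local}, the derivations $\pi^c\partial_\pi$ and $\pi^c \partial_x$ preserve $\sA$. In case (2), this holds with $c = 1$, and $\sA$ is a graded subring of $A$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:Gen}, it suffices to consider an element $u \in \sA \cap A_{\le \delta}$. Taking homogeneous components and applying $\partial_x$ are linear over $q$-th powers, and neither operation raises the degree of an element of $K(x)$. By \eqref{eqn:Frob}, the homogeneous components $u_j$ of $u$ therefore lie in $A_{\le \delta q}$, and so do $\partial_\pi u$ and $\partial_x u$.

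Let $y$ be a new variable and put $f = \pi^c(\partial_\pi u + y\, \partial_x u) \in A[y]$. The coefficients of its characteristic polynomial are elements of $K[x,y]$ of total degree at most $M$. The derivation $\partial_\pi + a' \partial_x$ kills $x - a - a'\pi$, so it induces $d/d\pi$ on $A_{a + a'\pi}$. On a factor $\kappa((\varpi))$ of this algebra we have $d/d\pi = (d\pi/d\varpi)^{-1} d/d\varpi$, and $d\pi/d\varpi$ generates the different. Hence $\pi^c\, d/d\pi$ preserves the ring of integers, and we may take $c = 1$ in the tame case.

It follows that the coefficients above take values in $R$ at $(x,y) = (a + a'\pi, a')$ for all $(a,a') \in \Sigma$. If one of them were not in $R[x,y]$, its leading term in $\pi$ would be a nonzero polynomial of degree at most $M$ vanishing on $\Sigma$. So $f$ is integral over $R[x,y]$, and $f \in \sA[y]$. This proves the assertions on the derivations.

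In case (2), let $(a,0) \in \Sigma$. The map $A \to A_a$ respects the gradings. A factor of $A_a$ has the form $\kappa((\varpi))$, where $\varpi^e = \pi$ and $p \nmid e$. Its homogeneous pieces are the $\varpi^i \kappa((\varpi^q))$, so its ring of integers is graded. Thus $u_j$ is integral at more than $M$ constant values of $x$. The same argument, now in one variable, gives $u_j \in \sA$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Local}]
Let $\sO_L$ be the localization of $\sA$ at a minimal prime over $\pi$, with fraction field $L$ and valuation $v$.

We first prove (1). The residue field of $\sO_L$ is finite over $\kappa(x)$. So the finite module $\Omega^1_{\sO_L/\F_p}$ has two generators. It has rank two, and is therefore free. The formula $du = \partial_\pi u\, d\pi + \partial_x u\, dx$ and Lemma~\ref{lem:Stable} now show that $\pi^c$ kills $\Omega^1_{\sO_L/R[x]}$. The Fitting ideal of this module thus contains $\pi^{2c}$. It equals the different, because an extension of regular rings is a local complete intersection (see \cite[\S~10]{Kunz}).

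Let $\sA^\vee$ be the dual of $\sA$ under the trace form. We have shown that $\sA^\vee \subset \pi^{-2c}\sA$ in codimension one, hence everywhere. An element $u \in A \otimes \ov{K}$ with $|u| \le 1$ lies in $\sA^\vee \otimes_R \ov{R}$. Therefore $\partial_x u \in \pi^{-3c} \sA \otimes_R \ov{R}$. We obtain (1) by scaling $u$.

For (2), write $L = L_0 \otimes_{K^q} K$, where $L_0$ is the corresponding factor of the total quotient ring of $A_0$. The ring $\sO_L$ is graded by Lemma~\ref{lem:Stable}, since denominators can be taken to be $q$-th powers. We claim that $L_0/K^q(x)$ is tame at $v$. Let $e \le n$ be its ramification index. Then $v(L_0^\times) = (q/e)\Z$, and $q/e \ge p \ge 2$.

As $\pi\partial_x$ preserves $\sO_L$ and is $K$-linear, we have $v(\partial_x w) > v(w) - 2$ for $w \in L^\times$. Since $\partial_x$ preserves $L_0$, this forces $v(\partial_x w) \ge v(w)$ for $w \in L_0^\times$. So $\partial_x$ induces a derivation of the residue field $l$ of $L_0$ with $\partial_x x = 1$. It follows that $l/\kappa(x)$ is separable, and that the kernel of $\partial_x$ on $l$ is $l^p$.

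Suppose that $p \mid e$. Let $\varpi$ be a uniformizer of $L_0$ and put $w = \varpi^{e/p}/\pi^{q/p}$. This is a unit of $\sO_L$, homogeneous of nonzero degree. The unit $w^p$ lies in $L_0$ and is killed by $\partial_x$. Hence there is a unit $z \in L_0$ with $v(w^p - z^p) \ge q/e \ge p$. Then $(w - z)/\pi$ lies in $\sO_L$, while its homogeneous component $-z/\pi$ does not. This contradiction proves the claim.

By Abhyankar's lemma, there is a finite extension $K'/K^q$, with valuation ring $R'$, such that the integral closure $\sA'$ of $R'[x]$ in $A_0 \otimes K'$ is \'etale in codimension one. Then $\sA'$ is self-dual and stable under $\partial_x$. As in the proof of (1), the ring $\sA' \otimes_{R'} \ov{R}$ is the unit ball of $A \otimes \ov{K}$. This proves (2).
\end{proof}

\section{The height of a cover}\label{sec:Height}
In this section, we combine the local estimates over all places. Let $\kappa$ be algebraically closed of characteristic $p$, and let $F = \kappa(t)$. We normalize the absolute values of $F/\kappa$ so that $\log |\pi|_v = -1$ for a uniformizer $\pi$. The height of an element of $\ov{F}$ means its absolute logarithmic height.

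Fix $n$ and $\delta$, and let $M$ be as in \eqref{eqn:M}. Fix a finite set $I \subset \Fb$ with $0 \in I$ and $|I| > M$.

\begin{thm}\label{thm:Height}
Let $S$ be a finite set of places of $F$ containing $\infty$, and let $c \ge 1$. Let $A$ be a finite \'etale $F[x]$-algebra of rank $n$ with $\delta(A) \le \delta$. Suppose that for every $\sigma \in I + It$, the algebra $A_\sigma$ is tame outside $S$, and its discriminant has valuation at most $c$ at each place of $S$.

Then there is an element of $(A \otimes \ov{F})_{\le \delta}$ whose characteristic polynomial $P \in \ov{F}[x,z]$ has the following properties.
\begin{enumerate}
\item $P(0,z)$ is separable.
\item The coefficients of $P$ have height at most $n^2(\delta + 1)(3c|S| + 1)$.
\end{enumerate}
\end{thm}
\begin{proof}
Put $\ov{A} = A \otimes \ov{F}$. For a place $w$ of $\ov{F}$, let $|\cdot|_w$ be the spectral norm on $\ov{A}$ for the Gauss norm with $\|x\|_w = \max(1, |t|_w)$.

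At the place $t = b$, we take $\pi = t - b$ and write $a + a't = (a + a'b) + a'\pi$. At $\infty$, we take $\pi = 1/t$ and use the coordinate $x/t$, in which this point is $a' + a\pi$. In both cases the resulting set $\Sigma$ is the image of $I \times I$ under a linear automorphism. So it lies on no curve of degree at most $M$. At the finite places it contains $I \times \{0\}$. Theorem~\ref{thm:Local} therefore gives
\begin{equation}\label{eqn:der}
|x \partial_x u|_w \le C_w |u|_w,
\end{equation}
where $\log C_w = 3c$ for $w$ above $S$, and $C_w = 1$ otherwise.

Since $\ov{A}$ is \'etale over $\ov{F}[x]$, every $u \in \ov{A}$ has a unique expression $u = \sum_{j=0}^{p-1} x^j \psi_j(u)^p$ with $\psi_j(u) \in \ov{A}$. For a rational function $r$ we have $\deg \psi_j(r) \le (\deg r)/p$. So \eqref{eqn:Frob} with $q = p$ shows that the $\psi_j$ preserve $\ov{A}_{\le \delta}$. Moreover,
\[
x^j \psi_j(u)^p = \big(1 - (x\partial_x - j)^{p-1}\big)u .
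\]
By \eqref{eqn:der}, it follows that $|\psi_j(u)|_w^p \le C_w^{p-1}|u|_w$.

For $u$ defined over a finite extension $F'/F$, put
\[
h(u) = \frac{1}{[F':F]} \sum_w e_w \log \max(1, |u|_w),
\]
where $w$ runs over the places of $F'$ and $e_w$ is the ramification index over $F$. This is finite and independent of $F'$. We have shown that
\[
h(\psi_j(u)) - 3c|S| \le p^{-1}\big(h(u) - 3c|S|\big).
\]

If a finite subset of $\ov{A}_{\le \delta}$ generates $\ov{A}$ as an $\ov{F}[x]$-algebra, then so does the union of its images under the $\psi_j$. By iteration, we find generators in $\ov{A}_{\le \delta}$ with $h \le 3c|S| + 1$. By \eqref{eqn:split}, we need at most $n(\delta+1)$ of them. A general $\kappa$-linear combination $u$ of these separates the points over $x = 0$, and $h(u) \le n(\delta+1)(3c|S|+1)$. The coefficients of its characteristic polynomial have height at most $n\,h(u)$.
\end{proof}

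\section{Trivialization on a cover}\label{sec:Triv}
Throughout this section, $G$ is a finite group and $\tau$ is a conjugation invariant function on $G$. In characteristic $p > 0$, we assume that
\begin{equation}\label{eqn:tau}
\tau(g) \neq \tau(1) \quad \mbox{for every } g \in G \mbox{ of order } p.
\end{equation}
Composing the monodromy of a $G$-torsor $Y$ with $\tau$ gives a class function $\tau(Y)$ on its base.

\subsection{Torsors on the fibers of a pencil}\label{sec:Pencil}
Let $F = \kappa(t)$ be as in \S~\ref{sec:Height}, and put $H = \Fb + \Fb\, t$ and $B = \A^{m-1}_F$. Let $Z \to B \times \A^1$ be a cover. We write $Z_b$, $Z^\sigma$ and $Z_b^\sigma$ for its restrictions to $\{b\} \times \A^1$, to $B \times \{\sigma\}$ and to $(b, \sigma)$.

\begin{prop}\label{prop:Pencil}
Suppose given $G$-torsors $Y_b \to Z_b$ for $b \in \Fb^{m-1}$, and class functions $\chi^\sigma$ on $Z^\sigma$ for $\sigma \in H$. Assume the following.
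\begin{enumerate}
\item The numbers $\delta(\sO(Y_b))$ are bounded.
\item The class functions $\tau(Y_b)$ and $\chi^\sigma$ agree on $Z_b^\sigma$ for all $b$ and $\sigma$.
\end{enumerate}
Then there are a dense open $B_1 \subset B$ and a cover $Z_1 \to Z \times_B B_1$ such that $Y_b$ is trivial on $Z_{1,b} \otimes \ov{F}$ for every $b \in \Fb^{m-1}$ lying in $B_1$.
\end{prop}
\begin{proof}
Suppose not. Then for each pair $(B_1, Z_1)$, the set of $b$ in $B_1$ at which the conclusion fails is nonempty. These sets form a filter base. Choose an ultrafilter containing them.

Let $\Omega \subset F^* \subset L$ be the ultrapowers of $\kappa \subset F \subset \ov{F}$. The fields $\Omega$ and $L$ are algebraically closed. The points $b$ define a point $\beta \in \Omega^{m-1}$. It is generic over $F$, because the ultrafilter contains every dense open subset of $B$. By (1) and \eqref{eqn:split}, the torsors $Y_b$ are described by a bounded number of polynomials of bounded degree in $x$. So they define a $G$-torsor $Y$ on $Z_\beta \otimes F^*$.

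We shall show that $Y_L$ is defined over $\ov{F(\beta)}$. It is then trivialized by the geometric generic fiber of some $Z_1$. By {\L}o\'s's theorem, $Y_b$ is trivial on $Z_{1,b} \otimes \ov{F}$ for a set of $b$ in the ultrafilter. This contradicts the choice of the ultrafilter.

\smallskip
\emph{Step 1: $Y_L$ is defined over $\ov{\Omega(t)}$.}
Choose $I$ as in \S~\ref{sec:Height} for the algebras $\sO(Y_b)$, and let $\sigma \in I + It$. There is a cover $W \to Z^\sigma$ on which $\chi^\sigma$ is constant. Its value is $\tau(1)$, by (2). The cover $W \to B$ extends over $\A^{m-1}_\kappa \times (\P^1_\kappa \setminus S)$ for a finite set $S \ni \infty$. So the \'etale $F$-schemes $W_b$ are unramified outside $S$. By specializing the discriminant of a primitive element, we see that their discriminants are bounded for $b$ in a dense open set.

By (2) and \eqref{eqn:tau}, the pull-back of $Y_b$ to $W_b$ has monodromy of order prime to $p$. Hence the fiber of $Y_b$ over $\sigma$ is tame outside $S$ and has bounded discriminant at $S$. As $I + It$ is finite, Theorem~\ref{thm:Height} applies with the same $S$ and $c$ for all $b$ in a dense open set.

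The families of bounded height form an algebraically closed subfield $L_{\rm bd} \subset L$. Theorem~\ref{thm:Height} gives a function on $Y_L$ whose characteristic polynomial is separable and lies in $L_{\rm bd}[x,z]$. So $Y_L$ is defined over $L_{\rm bd}$. It is also defined over $\ov{F^*}$. An element of bounded height and bounded degree over $F$ has a minimal polynomial of bounded height. Hence
\[
L_{\rm bd} \cap F^* = \Omega(t), \qquad L_{\rm bd} \cap \ov{F^*} = \ov{\Omega(t)}.
\]
Step 1 now follows from Lemma~\ref{lem:Field}. The $G$-action and the map to $Z_\beta$ descend by full faithfulness.

\smallskip
\emph{Step 2: there are a finite separable extension $F_1/\Omega(t)$ and a $G$-torsor $Y'$ on $Z_\beta \otimes F_1$ such that $Y'_L \cong Y_L$ and}
\begin{equation}\label{eqn:agree}
\tau(Y') = \chi^\sigma \ \mbox{ on } \ Z^\sigma_\beta \otimes F_1, \quad \mbox{for all } \sigma \in H.
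\end{equation}
By Step 1, there is a torsor $Y'$ over some $F_1$ which becomes isomorphic to $Y$ over a finite separable extension $F_1^*$ of $F_1F^*$. The field $\Omega(t) = L_{\rm bd} \cap F^*$ is algebraically closed in $F^*$. So the absolute Galois group of $F_1^*$ has open image in that of $\Omega(t)$. After enlarging $F_1$ inside $F_1^*$, we may assume that this image is the absolute Galois group of $F_1$.

For fixed $\sigma$, condition (2) concerns the Galois action on \'etale $F$-schemes of bounded degree. It therefore passes to the ultraproduct. Thus \eqref{eqn:agree} holds over $F_1^*$, and hence over $F_1$.

\smallskip
\emph{Step 3: $Y'$ is geometrically defined over $\ov{F(\beta)}$.}
Put $\kappa_1 = \ov{\kappa(\beta)}$, so that $\ov{F(\beta)} = \ov{\kappa_1(t)}$. The torsor $Y'$ is geometrically defined over $\ov{\Omega_1(t)}$, where $\Omega_1 \subset \Omega$ has finite transcendence degree over $\kappa_1$. We may now enlarge $\Omega$. Since $\Omega$ and $\ov{\kappa_1(t)}$ are linearly disjoint over $\kappa_1$, we can choose an automorphism $\gamma$ of $\ov{\Omega(t)}$ over $\ov{\kappa_1(t)}$ which preserves $\Omega$, and for which $\Omega_1$ and $\gamma\Omega_1$ are algebraically independent over $\kappa_1$. Then
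\begin{equation}\label{eqn:meet}
\ov{\Omega_1(t)} \cap \gamma\,\ov{\Omega_1(t)} = \ov{\kappa_1(t)}.
\end{equation}

The right side of \eqref{eqn:agree} comes from $F(\beta)$. So both $Y'$ and $\gamma Y'$ satisfy \eqref{eqn:agree} over $F_2 = F_1 \cdot \gamma F_1$. Regard their base changes to $F_2$ as covers of $\A^1_{\Omega(t)}$, and choose a connected Galois cover $W'$ of $\A^1_{\Omega(t)}$ which splits both. It extends to an irreducible surface over $\Omega$ which dominates the $(t,x)$-plane. By Bertini's theorem \cite[Th\'eor\`eme~6.3]{Jou}, the inverse image of a general line $x = a + a't$ is irreducible. As $\Fb^2$ is dense in $\A^2_\Omega$, the fiber of $W'$ over some $\sigma \in H$ is connected. Applying \eqref{eqn:agree} to this $\sigma$, we get
\[
\tau(Y') = \tau(\gamma Y') \ \mbox{ on } \ Z_\beta \otimes F_2 .
\]

Let $C$ be a component of $Z_\beta \otimes \ov{\Omega(t)}$. It is defined over $\ov{\kappa_1(t)}$. Let $\rho$ be the monodromy of $Y'$ on $C$, and put
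\[
N = \{h \in \pi_1(C) \mid \tau(\rho(gh)) = \tau(\rho(g)) \mbox{ for all } g \in \pi_1(C)\}.
\]
This open normal subgroup depends only on the class function $\tau(Y')$. So the corresponding cover $C_N$ is isomorphic to $\gamma C_N$. It is a quotient of a component of $Y'$, hence defined over $\ov{\Omega_1(t)}$. By \eqref{eqn:meet} and Lemma~\ref{lem:Field}, it is defined over $\ov{\kappa_1(t)}$.

Finally, $\rho(N)$ has order prime to $p$ by \eqref{eqn:tau}. The prime-to-$p$ fundamental group of a smooth curve does not change under extension of algebraically closed fields \cite[Expos\'e~XIII, \S~2]{SGA1}. So the Galois cover of $C_N$ which trivializes $\rho$ is also defined over $\ov{\kappa_1(t)}$. This proves Step 3 and the proposition.
\end{proof}

\subsection{From one pencil to all points}\label{sec:All}
We return to the field $k$ and the scheme $X$ of \S~\ref{sec:Notn}, and assume that $m \ge 2$.

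\begin{thm}\label{thm:Triv}
Let $\chi$ be a class datum on $X$ with $\chi_C = \tau(Y_C)$, where the $Y_C$ are $G$-torsors with bounded ramification. Suppose that $\chi$ is lisse on every smooth locally closed subscheme of dimension $m - 1$.

Then there is a connected Galois cover $X'$ of a dense open $U \subset X$ with the following property. For every curve $C$ meeting $U$, the function $\chi_C$ equals $\tau(1)$ on the kernel of $\pi_1(C_U) \to \Gal(X'/U)$.
\end{thm}
\begin{proof}
Say that $\chi$ is trivial at a point if it is constant with value $\tau(1)$ there. By Lemma~\ref{lem:Hilbert}, it suffices to find a nonempty \'etale $X$-scheme $X'$ such that $\chi$ is trivial at all its closed points. Indeed, we can then pass to a Galois closure of a component. We may shrink $X$.

We first arrange an \'etale map $X \to B \times \A^1$, with $B$ open in $\A^{m-1}_k$, and a cover $X_1 \to X$ such that the following hold.
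\begin{enumerate}
\item[(a)] The inverse image $Z$ of $B \times \{0\}$ in $X_1$ is a cover of $B$, and meets every component of every geometric fiber of $X_1 \to B$.
\item[(b)] For every special closed point $b \in B$, the torsor $Y_b$ given by the $Y_C$ on $X_b$ is trivial on the geometric fiber of $X_1$ over $b$.
\end{enumerate}
Here all points are special in characteristic zero. In characteristic $p$, the special points are those with coordinates in $\Fb$.

In characteristic zero this is Wiesend's argument (see \cite[\S~4]{KSc}). We may assume that $X$ is a cover of the complement in $B \times \A^1$ of a divisor which is finite \'etale over $B$ and misses $B \times \{0\}$. The geometric generic fiber of $X \to B$ carries finitely many $G$-torsors. After shrinking $B$, a single cover $X_1$ trivializes all of them. It then does so on every geometric fiber, by the specialization theorem of \cite[Expos\'e~XIII, \S~2]{SGA1}.

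In characteristic $p$, the field $k$ is finite and separable over a subfield $k_0(t)$, with $t$ transcendental over $k_0$. We regard $X$ as a smooth scheme over this subfield, and so assume that $k = k_0(t)$. By Kedlaya's theorem \cite[Theorem~1]{Kedlaya}, a dense open subset of $X$ is a cover of $\A^m_k$. We replace $X$ by this subset, and apply Proposition~\ref{prop:Pencil} to its base change to $F = \ov{k_0}(t)$.

The class functions $\chi^\sigma$ exist by our hypothesis, and condition (2) of the proposition is clear. We check condition (1). The curves $X_b$ have bounded degree over $k(b)$. By \eqref{eqn:bounded}, so do the discriminants $\fd(Y_b/X_b)$. The numbers $\delta(\sO(X_b))$ are bounded, since fixed module generators of $\sO(X)$ have bounded pole order on the $X_b$. Condition (1) follows from the transitivity of discriminants. The cover given by the proposition descends to a finite separable extension of $k$. It therefore yields $X_1$ as in (b), after shrinking $B$. Property (a) is automatic.

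Now $\chi$ is lisse on $Z$. Choose a cover $T \to B$ which splits $Z$, and such that $\chi$ is trivial on $Z \times_B T$. Put $X' = X_1 \times_B T$. Let $b \in T$ lie over a special point. By (a), each component of $X'_b$ has a $k(b)$-rational point at which $\chi$ is trivial. By (b), the monodromy of the torsor on this component factors through $\pi_1(b)$. So $\chi$ is trivial at every closed point of $X'_b$. This finishes the proof in characteristic zero.

In characteristic $p$, let $\sigma$ be a closed point of $\A^1_k$ with coordinate in $\Fb$. The fiber of $X'$ over $\sigma$ is \'etale over $\A^{m-1}_k$, and $\chi$ is lisse on it. We have just seen that $\chi$ is trivial at its special points. By Lemma~\ref{lem:Cheb}, it is trivial at all its closed points.

Finally, let $b$ be any closed point of $T$. Then $\chi$ is lisse on the curve $X'_b$, which is \'etale over $\A^1_{k(b)}$. It is trivial at the points whose last coordinate lies in $\Fb$. A second application of Lemma~\ref{lem:Cheb} shows that it is trivial at all closed points of $X'_b$.
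\end{proof}

\section{The main results}\label{sec:Main}
We prove Theorems~\ref{thm:Main-1} and~\ref{thm:Main-2} by induction on $m$. There is nothing to show for $m \le 1$. The bounds are necessary by \S~\ref{sec:Notn}, and the uniqueness statements follow from Lemma~\ref{lem:Hilbert}.

\subsection{Covering data}\label{sec:Cov}

\begin{proof}[Proof of Theorem~\ref{thm:Main-2}]
The indicator functions of the $N_C$ and the $N_x$ form a class datum $\chi$. Embed the groups $\pi_1(C)/N_C$ in one symmetric group $G$, and let $\tau$ be the indicator function of $1 \in G$. By induction, Theorem~\ref{thm:Triv} applies. It shows that the kernel of $\pi_1(C_U) \to \Gal(X'/U)$ maps into $N_C$.

By Proposition~\ref{prop:Descent}, $\chi$ comes from a class function on $X$. Apply Lemma~\ref{lem:Hilbert} to a finite quotient through which this function factors. We find that it is the indicator function of an open normal subgroup of $\pi_1(X)$. By the same lemma, it restricts to $\chi_C$ on every curve.
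\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Main-3}]
The kernels of the monodromy homomorphisms form a covering datum. By Theorem~\ref{thm:Main-2}, it comes from a finite quotient $\Gamma$ of $\pi_1(X)$. Choose $x_0$ such that $\pi_1(x_0)$ maps onto $\Gamma$. Then $Y_{x_0}$ defines a homomorphism $\Gamma \to G$, and hence a $G$-torsor $Y$ on $X$.

We have $Y|_C \cong Y_C$ whenever the image of $C$ contains $x_0$ as a regular point. Lemma~\ref{lem:Curves} now gives $Y|_x \cong Y_x$ for all $x$. For an arbitrary curve $C$, apply Lemma~\ref{lem:Hilbert} to the joint monodromy of $Y|_C$ and $Y_C$ in $G \times G$. The two homomorphisms are conjugate at the resulting point, so they are conjugate.
\end{proof}

\subsection{Lisse sheaves}\label{sec:Lisse}
Let $\sO$ be the ring of integers of $E$ and let $\lambda$ be its maximal ideal.

\begin{lem}\label{lem:Unip}
For every $j \ge 1$ there is an $n \ge 1$ with the following property. Let $N \lhd \Pi \subset \GL_r(\sO)$ be subgroups such that every element of $N$ has characteristic polynomial $(z-1)^r$ modulo $\lambda^n$. Then $\Tr(gh) \equiv \Tr(g)$ modulo $\lambda^j$ for all $g \in \Pi$ and $h \in N$.
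\end{lem}
\begin{proof}
Suppose there is a counterexample $(\Pi_n, N_n, g_n, h_n)$ for every $n$. Take limits in the compact group $\GL_r(\sO)$ along a nonprincipal ultrafilter. We obtain groups $N \lhd \Pi$, with $N$ unipotent, and elements $g \in \Pi$ and $h \in N$ with $\Tr(gh) \neq \Tr(g)$. But a normal unipotent subgroup acts trivially on the semisimplification of $E^r$, by the theorems of Clifford and Kolchin.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main-1}]
Choose a lattice in each $V_C$, and let $\rho_C \colon \pi_1(C) \to \GL_r(\sO)$ be the resulting representation. Fix $j$, and let $n$ be as in Lemma~\ref{lem:Unip}.

Let $G = \GL_r(\sO/\lambda^n)$ and let $\tau$ be the characteristic polynomial. An element $g$ with $\tau(g) = \tau(1)$ has $\ell$-power order, so \eqref{eqn:tau} holds. The image of $\rho_C$ in $G$ is an extension of the image of the semisimplified residual representation by an $\ell$-group. Hence the corresponding $G$-torsors have bounded ramification. The functions $\tau \circ \rho_C$ belong to a class datum, and by induction Theorem~\ref{thm:Triv} applies to it.

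By Lemma~\ref{lem:Unip}, the trace of $\rho_C$ modulo $\lambda^j$ factors through $\pi_1(C_U) \to \Gal(X'/U)$. Proposition~\ref{prop:Descent} now gives a class function $\theta_j \colon \pi_1(X) \to \sO/\lambda^j$ which induces these traces. The $\theta_j$ are compatible by Lemma~\ref{lem:Hilbert}. Let $\theta \colon \pi_1(X) \to \sO$ be their limit.

By Lemma~\ref{lem:Hilbert}, an identity among values of $\theta_j$ can be checked at a single closed point, where $\theta_j$ is the reduction of a trace. So $\theta$ is a continuous pseudo-character of dimension $r$. By \cite[Theorem~1]{Taylor}, it is the trace of a continuous semisimple representation $V$ over a finite extension of $E$. The restrictions of $V$ have the same traces as the $V_C$ and the $V_x$, hence the same semisimplifications.

It remains to see that $V$ is defined over $E$. Its image is a compact $\ell$-adic Lie group, whose Frattini subgroup is open. By Lemma~\ref{lem:Hilbert}, there is a closed point $x$ such that $\pi_1(x)$ has the same image as $\pi_1(X)$. Then $V|_x$ is semisimple, and it is isomorphic to the scalar extension of the semisimplification of $V_x$. So $V$ has a model over $E$.
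\end{proof}

\begin{remk}\label{remk:Sharp}
In characteristic $p$, the bound on the ramification in Theorem~\ref{thm:Main-2} does not follow from the bound on the degree. Enumerate the integral curves $C_i = \{g_i = 0\}$ in $\A^2_k$. No finite extension of $k$ is closed under Artin--Schreier extensions. So there is a multiple $f_i$ of $g_1 \cdots g_{i-1}$ such that the torsor $z^p - z = f_i$ is nontrivial at a regular point of $C_i$.

For any sequence $\epsilon_i \in \{0,1\}$, the sum $\sum_i \epsilon_i f_i$ is finite on each curve. It thus defines a compatible family of $\Z/p$-torsors. These families are pairwise distinct, whereas $H^1(\A^2_k, \Z/p)$ is countable. By the proof of Corollary~\ref{cor:Main-3}, some of the associated covering data are not effective.
\end{remk}

\begin{thebibliography}{SGA1}

\bibitem[BKS]{BKS} F. Binda, A. Krishna and S. Saito, \emph{Bloch's formula for 0-cycles with modulus and higher dimensional class field theory}, J. Algebraic Geom. \textbf{32} (2023), 323--384.

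\bibitem[Chr]{Christol} G. Christol, \emph{Ensembles presque p\'eriodiques $k$-reconnaissables}, Theoret. Comput. Sci. \textbf{9} (1979), 141--145.

\bibitem[Dri]{Drinfeld} V. Drinfeld, \emph{On a conjecture of Deligne}, Mosc. Math. J. \textbf{12} (2012), 515--542.

\bibitem[EK]{EK} H. Esnault and M. Kerz, \emph{A finiteness theorem for Galois representations of function fields over finite fields (after Deligne)}, Acta Math. Vietnam. \textbf{37} (2012), 531--562.

\bibitem[FJ]{FJ} M. Fried and M. Jarden, \emph{Field arithmetic}, third edition, Springer, 2008.

\bibitem[Gat]{Gatine} F. Gatine, \emph{Pointwise to global good reduction problems}, arXiv:2610.36291.

\bibitem[GR]{GR} P. C. Gilmore and A. Robinson, \emph{Metamathematical considerations on the relative irreducibility of polynomials}, Canad. J. Math. \textbf{7} (1955), 483--489.

\bibitem[Jou]{Jou} J.-P. Jouanolou, \emph{Th\'eor\`emes de Bertini et applications}, Progr. Math. 42, Birkh\"auser, 1983.

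\bibitem[Ked]{Kedlaya} K. Kedlaya, \emph{More \'etale covers of affine spaces in positive characteristic}, J. Algebraic Geom. \textbf{14} (2005), 187--192.

\bibitem[KSa]{KeS} M. Kerz and S. Saito, \emph{Chow group of 0-cycles with modulus and higher-dimensional class field theory}, Duke Math. J. \textbf{165} (2016), 2811--2897.

\bibitem[KSc]{KSc} M. Kerz and A. Schmidt, \emph{Covering data and higher dimensional global class field theory}, J. Number Theory \textbf{129} (2009), 2569--2599.

\bibitem[Kun]{Kunz} E. Kunz, \emph{K\"ahler differentials}, Vieweg, 1986.

\bibitem[Sai]{Saito} T. Saito, \emph{Wild ramification and the cotangent bundle}, J. Algebraic Geom. \textbf{26} (2017), 399--473.

\bibitem[Ser]{Serre} J.-P. Serre, \emph{Zeta and $L$ functions}, in: Arithmetical Algebraic Geometry, Harper and Row, 1965, 82--92.

\bibitem[SGA1]{SGA1} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.

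\bibitem[Tay]{Taylor} R. Taylor, \emph{Galois representations associated to Siegel modular forms of low weight}, Duke Math. J. \textbf{63} (1991), 281--332.

\bibitem[Wie]{Wiesend} G. Wiesend, \emph{A construction of covers of arithmetic schemes}, J. Number Theory \textbf{121} (2006), 118--131.

\end{thebibliography}
\end{document}
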